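\documentclass{article}
\usepackage[english]{babel}
\usepackage{amsthm,amsmath,amssymb,enumerate,graphicx,hyperref}
\usepackage[left=20mm,top=35mm,bottom=30mm,right=20mm]{geometry}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{Remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{theoremintro}{Theorem}
\renewcommand{\thetheoremintro}{\Alph{theoremintro}}
\numberwithin{definition}{section}

\newcommand{\mA}{\mathcal{A}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\acl}{\operatorname{acl}}
\newcommand{\ind}{\perp}
\newcommand{\pr}[1]{\langle #1\rangle}

\title{Countable primitive ultrahomogeneous edge-colored graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

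\begin{abstract}
\noindent
We classify the countably infinite primitive ultrahomogeneous complete graphs whose edges are colored with finitely many colors. Each of them is determined by its triangles, which satisfy a Helly condition, together with constraints of Henson type. For two colors, this is the primitive case of the theorem of Lachlan and Woodrow. For three colors, we obtain an explicit list, which completes the classification of the countable ultrahomogeneous $3$-edge-colored complete graphs. The main tool is an operation on colors that we call folding. It also follows that all of these structures have a stationary independence relation, and that their ages have the extension property for partial automorphisms and become Ramsey classes when ordered.
\end{abstract}

\section{Introduction}

A countable relational structure is ultrahomogeneous if all isomorphisms between its finite substructures are induced by automorphisms. Lachlan and Woodrow~\cite{LW80} determined the infinite ultrahomogeneous graphs. The heart of their theorem is the primitive case: up to complementation, the only constraint that can be imposed is a bound on the size of cliques. Later classifications, such as those of tournaments~\cite{Lac84}, directed graphs~\cite{Che98} and ordered graphs~\cite{Che22}, each treat one small language.
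\medskip

In this article, we consider complete graphs with any finite number of edge colors, that is, structures in a finite symmetric binary language. Lockett and Truss~\cite{LT14} treated the multipartite case. Brenner and Heinrich~\cite{BH23} classified the ultrahomogeneous graphs on two imprimitive vertex color classes and proposed edge-colored versions as a next step. Without vertex colors, the problem was open already for three edge colors. There, the finite and the imprimitive examples are known (see Cherlin~\cite{Che99}), as are those with a simple theory (Aranda~\cite{Ara15}) and the metrically homogeneous graphs of diameter three (Amato, Cherlin and Macpherson~\cite{ACM21}). The remaining primitive case is one of the two problems to which the second volume of~\cite{Che22} is devoted.
\medskip

For more colors, there are lists of primitive examples defined by forbidden triangles, due to Cherlin~\cite{Che98} for four colors and to Kone\v{c}n\'y~\cite{Kon18} for five. Further examples arise by forbidding larger graphs in colors that are never needed for amalgamation. Such graphs are called Henson constraints. Kone\v{c}n\'y~\cite[Conjecture~1]{Kon18} conjectured that every primitive strong amalgamation class consists of generalized metric spaces subject to Henson constraints (see also \cite[Chapter~18]{Che22} and~\cite{EHKLZ}).
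\medskip

We prove that, for every number of colors, all constraints other than triangles are Henson constraints. Call a countably infinite primitive ultrahomogeneous complete graph with finitely many edge colors a \emph{PUH graph}. A color $\beta$ is a \emph{weakening} of a color $\alpha$ if recoloring a single edge from $\alpha$ to $\beta$ never leads out of the age. A color is \emph{minimal} if it is a weakening of each of its weakenings. Every color has a minimal weakening, so the minimal colors suffice for amalgamation.

\begin{theoremintro}\label{theo:a}
In a PUH graph, no minimally omitted graph on at least four vertices has an edge of minimal color.
\end{theoremintro}

This reduces the classification to a finite condition on triangles. A set $T$ of colored triangles defines a multivalued product of colors: $\alpha\circ\beta$ consists of the possible third sides of a triangle with sides $\alpha$ and $\beta$. We call $T$ a \emph{Helly system} if this product is associative, long products contain everything, and pairwise intersecting products have a common color (see Definition~\ref{def:helly}). A color $\beta$ \emph{dominates} $\alpha$ if $T$ is closed under recoloring a side from $\alpha$ to $\beta$.

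\begin{theoremintro}\label{theo:b}
The PUH graphs are precisely the Fra\"iss\'e limits of the following classes. Take a Helly system~$T$ and a set $\mH$ of finite edge-colored complete graphs on at least four vertices such that every color occurring in $\mH$ is dominated by a color not occurring in $\mH$. The class consists of all finite edge-colored complete graphs whose triangles lie in $T$ and which omit the graphs in $\mH$.
\end{theoremintro}

For three colors, the result is explicit. Together with~\cite{Che99}, it completes the classification in this language.

\begin{theoremintro}\label{theo:c}
Up to renaming the colors, the PUH graphs with colors $1,2,3$ are the Fra\"iss\'e limits of
\begin{enumerate}[(i)]
\item the classes defined by omitting a set of graphs on at least three vertices that use only the colors $1$ and $2$, and
\item the class defined by omitting the triangles $111$, $113$ and $122$.
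\end{enumerate}
\end{theoremintro}

We do not address the semigroup formulation of Kone\v{c}n\'y's conjecture, but we obtain its main consequences. Every PUH graph has a stationary independence relation, and its age has the extension property for partial automorphisms and the ordered Ramsey property (Corollary~\ref{cor:ramsey}).
\medskip

Our proofs use no earlier classification, but they build on several known ideas. A minimally omitted graph cannot contain an edge whose color is forced by the other vertices; this observation is used, for instance, in \cite[Theorem~3.4]{BH23}, and Lemma~\ref{lem:good} is a variant of it. Controlling amalgams by Ramsey's theorem goes back to Lachlan~\cite{Lac84}. Folds are borrowed from the theory of dismantlable graphs~\cite{BW00}, and our completion procedure is modeled on the one for metrically homogeneous graphs in~\cite{ABH26}.
\medskip

Section~\ref{sec:prelim} fixes the terminology, and Section~\ref{sec:rank} shows that PUH graphs have no algebraic dependencies. In Section~\ref{sec:folding}, we introduce folding. Theorem~\ref{theo:a} is proven in Section~\ref{sec:omitted}, and Theorems~\ref{theo:b} and~\ref{theo:c} in Section~\ref{sec:classification}. Section~\ref{sec:conclusion} discusses the limits of the results.

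\section{Preliminaries}\label{sec:prelim}

Let $C$ be a finite set of colors. A \emph{graph} is a complete graph whose edges are colored by $C$, and $[uv]$ denotes the color of the edge $uv$. Throughout, $G$ is a PUH graph in which all colors of $C$ occur. A finite graph is \emph{realized} if it embeds into $G$, and \emph{omitted} otherwise. It is \emph{minimally omitted} if it is omitted and all of its proper induced subgraphs are realized. The realized graphs form the \emph{age} of $G$. We refer to~\cite{Hod93} for Fra\"iss\'e's theorem. By ultrahomogeneity, a realized graph can be embedded over any copy of one of its subgraphs; we use this without mention. By primitivity, the edges of each color form a connected spanning subgraph of~$G$.

\subparagraph{Sorts and rows.}
Let $Z\subseteq G$ be finite. An automorphism \emph{over} $Z$ fixes $Z$ pointwise, and $a\equiv_Z a'$ means that such an automorphism maps $a$ to $a'$. The orbits on $G\setminus Z$ are the \emph{sorts} over $Z$. Distinct vertices of the same sort are \emph{twins} over $Z$; this means that they send the same colors to $Z$. A \emph{row} on a finite set $D\subseteq G$ is a map $r\colon D\to C$. A vertex $x\notin D$ \emph{realizes} $r$ if $[xy]=r(y)$ for all $y\in D$. A set of vertices realizes a set $R$ of rows if $R$ is the set of their rows, repetitions being allowed. We write $r[y\to\alpha]$ for the row obtained by changing the value at $y$ to $\alpha$. The signs $+$ and $-$ denote the addition and removal of elements.

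\subparagraph{Forcing sets.}
Let $ab$ be an edge of minimal color $\gamma$. For every color $\beta$ that is not a weakening of $\gamma$, embed a graph witnessing this into $G$, with the critical edge at $ab$. Let $F$ consist of the other vertices used. Then every edge $a'b'$ with $a'\equiv_F a$ and $b'\equiv_F b$ is colored by a weakening of $\gamma$. We call a finite set $F\subseteq G\setminus\{a,b\}$ with this property a \emph{forcing set} for $ab$. Since $\gamma$ is minimal, such an edge $a'b'$ can be recolored with $\gamma$ in every realized graph containing it.

\subparagraph{Near colors.}
To \emph{clone} a vertex $v$ of a finite graph by $\nu\in C$ is to add a vertex $v'$ with $[vv']=\nu$ and $[v'u]=[vu]$ for all other $u$. The color $\nu$ is \emph{near} if cloning by $\nu$ preserves the age. Weakenings of near colors are near. By embedding witnesses as above, we find for every vertex $a$ a finite set $E\not\ni a$ such that all edges in the sort of $a$ over $E$ have near colors. We call $E$ a \emph{narrowing set} for $a$.

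\section{Independence}\label{sec:rank}

This section is preparatory. We use the rank of $\omega$-categorical structures, as presented in \cite[Section~2]{Sim22}, and we take algebraic closures in $G^{\mathrm{eq}}$. Juxtaposition denotes unions here. By \cite[Lemma~7.1]{Sim22}, the rank $n$ of $G$ is finite. We write $a\ind_B a'$ if $\rk(a/Ba')=\rk(a/B)$. The following properties are standard:
\begin{enumerate}[(R1)]
\item We have $\rk(a/B)=0$ if and only if $a\in\acl(B)$, and $\rk(aa'/B)=\rk(a/Ba')+\rk(a'/B)$.
\item Independence is symmetric and transitive, and types have independent extensions to larger finite sets.
\item If $a\ind_B a'$, then $\acl(Ba)\cap\acl(Ba')=\acl(B)$.
\item A vertex depends over $B$ on at most $n$ members of a family that is independent over $B$.
\end{enumerate}
Here (R4) holds since each such member lowers the rank. For simple theories, the next lemma is due to Koponen~\cite{Kop17}; compare also \cite[Question~7.2]{Sim22}.

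\begin{lemma}\label{lem:rankone}
The rank of $G$ is $1$.
\end{lemma}

\begin{proof}
Suppose that $n\geq2$. Let $a$ be a vertex and $H\subseteq G$ a finite set with $a\ind H$. A \emph{coordinate} of $a$ over $H$ is an element $e\in\acl(Ha)$ with $\rk(e/H)=1$. By the definition of the rank, coordinates exist for suitable $H$. We call $e$ a \emph{$\theta$-coordinate} if for every finite $H'\supseteq H$ with $a\ind H'$ there is a \emph{witness} $a'$, that is, a vertex with
\[[aa']=\theta,\qquad a'\equiv_{H'e}a,\qquad a'\ind_{H'e}a.\]
Note that then $\rk(a/H'a')=n-1$. Every coordinate is a $\theta$-coordinate for some color $\theta$. Otherwise, choose a counterexample $H_\theta$ for each $\theta$ and make these sets independent over $Hae$. Their union $H'$ is independent from $a$, and an independent conjugate of $a$ over $H'e$ is a witness for one of them. We fix $\theta$ such that $\theta$-coordinates exist.
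\medskip

Given a $\theta$-coordinate of $a$ over $H$, take $n+1$ conjugates of $H$ over $a$ that are independent over $a$, among them $H$, and a witness $a'$ over their union. All of them have the same type over $aa'$, so $H\ind aa'$ by (R4). Hence the two ends of any $\theta$-edge have a common $\theta$-coordinate over a set that is independent from the edge. Join two independent vertices by a $\theta$-path, and choose these sets for its edges independently. Their union, which we again call $H$, is independent from the path. By (R3), the coordinates along the path are not all interalgebraic over $H$. So some vertex $b$ has two $\theta$-coordinates $e_1\ind_H e_2$ over~$H$.
\medskip

Choose a witness $a$ for $e_1$ and a set $J$ of $n+1$ witnesses for $e_2$, all independent over $Hb$. Then $a\ind_{He_1}bJ$ and $J\ind_{He_2}b$. The latter gives $e_1\ind_H J$, and therefore $\rk(a/HJ)=(n-1)+1=n$. Since $a\equiv_{He_1}b$, the vertex $a$ has $\theta$-coordinates $e_1\ind_H f$. Let $a_1$ and $a_2$ be witnesses for $e_1$ and $f$ over $HJ$. They send the same colors to $HJa$, so an automorphism $\sigma$ over $HJa$ maps $a_1$ to $a_2$. Both $\sigma(e_1)$ and $f$ lie in $\acl(Ha)\cap\acl(Ha_2)$. As $\rk(a/Ha_2)=n-1$, they are interalgebraic over $H$. Thus $f\in\acl(Hb')$ for $b'=\sigma(b)$, and $\rk(a/Hbb')\leq n-2$.

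Every $d\in J$ has the type of $a$ over $H$ and, like $a$, is joined to $b$ and $b'$ by $\theta$. So $d\equiv_{Hbb'}a$. But by (R4), some $d\in J$ satisfies $\rk(d/Hbb')=\rk(d/Hb)=n-1$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:independent}
Every finite set of vertices is independent.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:rankone}, algebraic closure is a pregeometry on $G$. By primitivity, any two vertices are independent. Suppose that $A+a+b$ is a minimal dependent set, and let $\mu=[ab]$. Consider all triples $(H,a_1,a_2)$ such that $H$ is finite, $a_1,a_2\notin\acl(H)$, and some vertex of $H$ is joined to both $a_i$ by $\mu$. Let $S(H,a_1,a_2)$ be the set of colors of the pairs $a_1'a_2'$ that are independent over $H$ and satisfy $a_i'\equiv_H a_i$. Choose a triple for which this set is minimal. We may assume that $a_1,a_2$ are independent over $H$, and that the distinguished vertex of $H$ is $b$.

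Choose sets $A_i$ with $A_ia_ib\equiv Aab$ such that $A_1\ind_{a_1b}a_2$ and $A_2\ind_{a_2b}A_1a_1$. The set $A_1A_2a_1a_2b$ has rank $2|A|+1$, and it is spanned by $A_1A_2a_i$ for each $i$. Hence $a_1$ and $a_2$ are non-algebraic and interalgebraic over $A_1A_2$. Take $H'\equiv_{a_1a_2}H$ independent from $A_1A_2$ over $a_1a_2$. Then $a_1$ and $a_2$ are still non-algebraic over $H''=H'A_1A_2$. By minimality, $[a_1a_2]\in S(H'',a_1,a_2)$. Since types are determined by colors, $a_1$ and $a_2$ are independent over $H''$, a contradiction.
\end{proof}

In particular, all sorts are infinite and the age has strong amalgamation. So whenever we embed a graph over a given set, we may keep the new vertices outside any prescribed finite set. Narrowing sets now show that near colors exist. \emph{For the rest of the paper, we fix a color $c$ that is near and minimal.} The \emph{components} of a sort are the connected components formed by its edges of color $c$.

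We call twins $x,x'$ over $A$ \emph{close} if for every finite set $B$, some conjugate of the pair over $A$ consists of twins over $A\cup B$. By cloning, twins joined by a near color are close.

\begin{lemma}\label{lem:finite}
Let $A\subseteq G$ be finite.
\begin{enumerate}[(i)]
\item Every sort over $A$ has finitely many components.
\item In the orbit over $A$ of a tuple of distinct vertices outside $A$, join two tuples if they differ in one entry. This yields finitely many connected components.
\item Let an $A$-invariant equivalence relation with finitely many classes be given on a set of tuples. If $x,x'$ are close twins over $A$, then some automorphism over $A$ maps $x'$ to $x$ and fixes every class.
\end{enumerate}
\end{lemma}

\begin{proof}
The component containing a $c$-edge $yy'$ lies in $\acl(Ay)\cap\acl(Ay')$. The component of a tuple $D$ lies in $\acl(A\cup(D-y))$ for all $y\in D$. By Lemma~\ref{lem:independent} and (R3), both lie in $\acl(A)$. This proves (i) and (ii). For (iii), let $B$ contain the entries of a representative of each class. The claim is clear for twins over $A\cup B$, and it is invariant under conjugation over $A$.
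\end{proof}

\section{Folding}\label{sec:folding}

This section is devoted to the following result. Its first part says that the colors at a vertex can be eliminated one at a time.

\begin{theorem}\label{theo:folding}
\begin{enumerate}[(i)]
\item There are sets $C=C_1\supset C_2\supset\dots\supset C_k=\{m\}$ with $C_j=C_{j+1}+\alpha_j$, and colors $\alpha_j'\in C_{j+1}$, with the following property. If all edges at some vertex of a realized graph have colors in $C_j$, then the graph remains realized when one of these edges is recolored from $\alpha_j$ to $\alpha_j'$.
\item Let $Z,W\subseteq G$ be finite and disjoint. Every component of every sort over $Z$ contains a vertex $x\notin W$ such that $[xy]=[xy']$ whenever $y,y'\in W$ are twins over $Z$ with $[yy']=c$.
\end{enumerate}
\end{theorem}

If no color could be eliminated, constraints would propagate along arbitrarily long paths. We show that the ends of such a path can be placed on an edge with a forcing set, where the constraint is violated.

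\subsection{Good quadruples and long paths}

A quadruple $(a,b,x,x')$ of distinct vertices is \emph{good} if $[ab]$ is minimal and $x,x'$ are twins over some forcing set for $ab$. This depends only on the six colors in the quadruple.

\begin{lemma}\label{lem:good}
Let $t$ be a row on $D$ and let $a,b\in D$. Suppose that $x,x'\notin D$ realize $t$ on $D-a$ and on $D-b$, respectively. If $(a,b,x,x')$ is good, then $t$ is realized.
\end{lemma}

\begin{proof}
Let $F$ be a forcing set as in the definition, and put $B=(D\cup F)-a-b$. An automorphism over $B$ maps $x$ to $x'$. So there is a vertex $b'\equiv_B b$ with $[x'b']=t(b)$, and we may take $b'\neq a$. In the graph on $(D-b)+b'+x'$, recolor $ab'$ with $[ab]$.
\end{proof}

\begin{lemma}\label{lem:mixing}
Let $B$ be finite and let $y_0,\dots,y_n$ be distinct vertices outside $B$, where $n$ is large in terms of $|B|$ and~$|C|$. For $i\in\{0,n\}$, let $y_i^*$ be equal to $y_i$ or a close twin of $y_i$ over $B$. Then there are vertices $y_1^*,\dots,y_{n-1}^*$ with $(y_{i-1}^*,y_i^*)\equiv_B(y_{i-1},y_i)$ for all $i$.
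\end{lemma}

\begin{proof}
Some sort $P$ over $B$ contains a subsequence $y_{i_0},\dots,y_{i_l}$ with $l\geq 2|C|^2$. Some color $\mu$ occurs at least $2|C|$ times between its consecutive members. We view colors as relations on $P$. All $B$-invariant binary relations on $P$ are symmetric, so they commute. The relation $\mu^2$ is reflexive, and it contains $c$ by cloning. Its powers increase, so $\mu^{2|C|}$ is an equivalence relation $E$ containing $c$. The composition $\Pi$ of the $l$ colors therefore satisfies $\Pi=E\Pi E$. Hence every vertex in the component of $y_{i_0}$ is joined to every vertex in the component of $y_{i_l}$ by a sequence whose steps are conjugate to those of $y_{i_0},y_{i_0+1},\dots,y_{i_l}$. Lemma~\ref{lem:finite}(iii), applied to the components of $P$, provides the initial and the final segment.
\end{proof}

\subsection{Retractions and tiles}

Fix a finite set $Z$ and a sort $X$ over $Z$. Until the end of this section, rows are defined on sets disjoint from $Z$, and they count as realized only if they are realized by a vertex of $X$.

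A \emph{retraction} is a family $\rho$ of idempotent maps $\rho_Y\colon C\to C$, one for each sort $Y$ over $Z$, with the following property. For all finite $L\subseteq X$ and $D\subseteq G\setminus Z$, the graph on $Z\cup D\cup L$ remains realized if every edge $xy$ with $x\in L$ and $y\in D\cup L$ is recolored with $\rho_Y([xy])$, where $Y$ is the sort of $y$. The identity maps form a retraction. Applying $\rho$ to the entries of a row gives its \emph{reduction}, and a row equal to its reduction is \emph{reduced}.

A \emph{fold} of $\rho$ consists of a sort $Y$ and distinct colors $\alpha,\alpha'$ fixed by $\rho_Y$ such that $r[y\to\alpha']$ is realized whenever $r$ is a realized reduced row, $y\in Y$, and $r(y)=\alpha$. In this case, we may follow $\rho_Y$ by the replacement $\alpha\mapsto\alpha'$. Recoloring one edge at a time shows that the result is again a retraction. Therefore some sequence of folds leads from the identity to a retraction without folds.
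\medskip

Let $\rho$ be a retraction and put $c^*=\rho_X(c)$. A vertex of $X$ with a reduced row can be cloned by $c^*$: clone it by $c$ and apply $\rho$. In the same way, twins in $X$ over a set $A\supseteq Z$ are close if they are joined by $c^*$ and their row on $A\setminus Z$ is reduced.

A \emph{$\rho$-line} on $D$ is a nonempty set of reduced rows that is realized by a finite $c^*$-clique in $X$. By cloning, each row can be given any multiplicity in the clique. A \emph{tile} is a maximal $\rho$-line on some set $D$. The \emph{kind} of $y\in D$ in a tile is the pair $(Y,S)$, where $Y$ is the sort of $y$ and $S$ is the set of values at $y$. A pair of distinct colors $s,s'\in S$ is \emph{loose} for this kind if, for every vertex $y$ of this kind in any tile, that tile has two rows that differ only at $y$ and take the values $s$ and $s'$ there.

\begin{lemma}\label{lem:tiles}
Let $R$ be a tile on $D$, realized by the clique $L$.
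\begin{enumerate}[(i)]
\item If $z\in X\setminus(D\cup L)$ is joined to all of $L$ by $c^*$, then the reduction of its row on $D$ lies in $R$.
\item Let $(Y,S)$ be a kind, let $r$ be a realized reduced row on $D'$, and let $y\in D'\cap Y$ with $r(y)\in S$. Then $r$ lies in a tile on $D'$ in which $y$ has kind $(Y,S)$.
\item Two tiles can be glued at vertices of the same kind. That is, there are copies of their domains over $Z$ that meet only in this vertex, such that the unions of compatible rows form a tile.
\item Any two rows $r,r'\in R$ are connected by a sequence in $R$ in which every step changes a single entry along a loose pair, and no step changes an entry at which $r$ and $r'$ agree.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), apply $\rho$ to $L+z$ and use the maximality of $R$. It follows that the value set of a kind is a maximal $\rho$-line on a single vertex. For (ii), extend a vertex realizing $r$ to a $c^*$-clique realizing $S$ at $y$, apply $\rho$, and pass to a maximal $\rho$-line on $D'$. For (iii), realize each of the two tiles by a clique indexed by the compatible pairs of rows, and amalgamate over $Z$, the clique and the common vertex. The resulting $\rho$-line is maximal because its two restrictions are.
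\medskip

For (iv), let $D_0$ be the set on which $r$ and $r'$ agree, view $D_1=D\setminus D_0$ as a tuple, and put $A=Z\cup L\cup D_0$. Extend the clique $L$ by two vertices $x,x'$ realizing $r,r'$. They are close twins over $A$. By Lemma~\ref{lem:finite}, an automorphism $\tau$ over $A$ maps $x'$ to $x$ such that $D_1$ and $\tau(D_1)$ are connected in their orbit by changes of single entries. We may assume that the intermediate tuples avoid $x$. The rows of $x$ on these tuples, transported back to $D_1$ and reduced, give a sequence from $r$ to $r'$. It lies in $R$ by (i).

To make all changes loose, we first glue further tiles to $R$: for every $y\in D$ and every pair that is not loose for its kind, we attach at $y$ a tile witnessing this. Extend $r$ and $r'$ to the large tile, connect them there, and restrict the sequence to $D$.
\end{proof}

\begin{lemma}\label{lem:nofold}
If $\rho$ has no fold, then every $\rho$-line consists of a single row.
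\end{lemma}

\begin{proof}
A \emph{state} consists of a kind $(Y,S)$, a value $u\in S$, and a set $U\subseteq S-u$ containing a value that forms a loose pair with $u$. Suppose that the claim fails. Then a state exists by Lemma~\ref{lem:tiles}(iv).
\medskip

\emph{Step 1: A long chain.} Consider a state. As there is no fold, there is for every $u'\in U$ a realized reduced row with value $u$ at a vertex of $Y$ that is no longer realized when this value is changed to $u'$. We put these rows into tiles and glue them. This gives a tile $R$ with a vertex $y$ of kind $(Y,S)$. Call a row $r\in R$ with $r(y)=u$ \emph{blocked} if $r[y\to u']\notin R$ for all $u'\in U$. By construction there is a blocked row, and by looseness there is an unblocked one with value $u$ at $y$. By Lemma~\ref{lem:tiles}(iv), some blocked row $r$ becomes unblocked through a loose change at a vertex $y^+\neq y$. Hence the kind of $y^+$, the value $r(y^+)$ and the set
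\[U^+=\{w\colon r[y\to u'][y^+\to w]\in R\text{ for some }u'\in U\}\]
form a new state.

We iterate this $n$ times, with $n$ large in terms of $|Z|$ and $|C|$, and glue the tiles. Thus we have tiles $R_1,\dots,R_n$ on sets $D_1,\dots,D_n$, vertices $y_{i-1},y_i\in D_i$, and states with values $u_i$ and sets $U_i$ at $y_i$. Put $a=y_0$ and $b=y_n$. Consider those rows of the glued tile that agree with the chosen blocked rows outside $\{y_0,\dots,y_n\}$, and let $Q$ be the set of their pairs of values at $(a,b)$. The blocked rows give $(u_0,u_n)\in Q$. Working backwards from $b$, we find an element of $Q$ in $U_0\times U_n$. Working forwards from $a$, we see that a value in $U_0$ at $a$ implies a value in $U_n$ at $b$. So $Q$ does not meet $U_0\times\{u_n\}$.

By Lemma~\ref{lem:tiles}(iv), the two elements of $Q$ just found are connected by a sequence $(s_i,w_i)$ in $Q$ whose changes are loose. Choose $i,j$ with $(s_i,w_j)\notin Q$ and $|i-j|$ minimal. This yields loose pairs $\{s,s'\}$ at $a$ and $\{w,w'\}$ at $b$ with
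\[(s,w)\notin Q,\qquad (s',w)\in Q,\qquad (s,w')\in Q.\]
Let the clique $L$ realize the glued tile, and extend it by vertices $x,x'$ whose rows witness $(s',w)\in Q$ and $(s,w')\in Q$, respectively.
\medskip

\emph{Step 2: A good quadruple.} Apply the looseness of $\{s,s'\}$ to a tile on $a$ together with a narrowing set for $a$. After an automorphism over $Z+a$, we obtain a narrowing set $E_a$ for $a$ on which $x$ and $x'$ have the same reduced row. Choose $E_b$ in the same way, and put $Z'=Z\cup E_a\cup E_b$.

Cloning $x$ and $x'$ by $c^*$ gives a clique $\{x_{ij}\colon 1\leq i,j\leq N\}$ of twins over $Z'$, for any $N$. All its permutations extend to automorphisms over $Z'$, and we may use any numbers of clones of $x$ and of $x'$. Hence there are vertices $a_i\equiv_{Z'}a$ and $b_j\equiv_{Z'}b$ with
\[[a_ix_{i'j'}]=\begin{cases}s'&\text{if }i'=i,\\ s&\text{otherwise,}\end{cases}\qquad
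[b_jx_{i'j'}]=\begin{cases}w&\text{if }j'=j,\\ w'&\text{otherwise.}\end{cases}\]
By Ramsey's theorem, we may shrink both index sets and renumber them, so that the $a_i$ form a monochromatic clique, the $b_j$ form a monochromatic clique, and all edges $a_ib_j$ have the same color, while $N$ is still as large as we wish. By weakening, we may assume that this last color is minimal. The colors of the two cliques are near, as $Z'$ contains $E_a$ and $E_b$. So the graph on the $a_i$ and $b_j$ arises from one edge by cloning with near colors. Consequently, there is a common forcing set $F$ for all edges $a_ib_j$, which avoids the $x_{ij}$ and whose size is bounded independently of $N$.

For large $N$, two vertices $x_{ii}$ and $x_{jj}$ are twins over $F$, so $(a_i,b_i,x_{ii},x_{jj})$ is good. Map $(x_{ii},x_{jj})$ to $(x,x')$ over $Z'$. We obtain a good quadruple $(a^*,b^*,x,x')$ in which $a^*$ and $b^*$ lie in the sorts of $a$ and $b$ over $Z'+x+x'$. Each of them is equal to $a$ or $b$, respectively, or is joined to it by a near color.
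\medskip

\emph{Step 3: The contradiction.} Apply Lemma~\ref{lem:mixing} with $B=Z+x+x'$, $y_0^*=a^*$ and $y_n^*=b^*$. Let $\sigma_i$ be an automorphism over $B$ that maps $(y_{i-1},y_i)$ to $(y_{i-1}^*,y_i^*)$. The vertices $x$ and $x'$ are twins over
\[W=Z\cup\bigcup_{i=1}^n\sigma_i\bigl(L\cup(D_i-y_{i-1}-y_i)\bigr).\]
In particular, $a^*,b^*\notin W$. By Lemma~\ref{lem:good}, there is a vertex $z\equiv_W x$ with $[za^*]=s$ and $[zb^*]=w$, which we choose different from all $y_i^*$. By Lemma~\ref{lem:tiles}(i), the reduction of the row of $\sigma_i^{-1}(z)$ on $D_i$ lies in $R_i$. These rows are compatible, and outside $\{y_0,\dots,y_n\}$ they agree with the row of $x$. Hence $(s,w)\in Q$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:folding}]
Let $\rho$ be a retraction without folds that is obtained from the identity by folds. By Lemma~\ref{lem:nofold}, the rows of the two ends of a $c$-edge in $X$ have the same reduction. So the same holds for any two vertices in a component of $X$.

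For (i), take $Z=\emptyset$. Then $X=G$ has only one component, so $\rho$ is constant. The sequence of folds gives the claim.

For (ii), let $x\in X$ have a reduced row on $W$, and let $y,y'\in W$ be as in the statement, of sort $Y$. By Lemma~\ref{lem:finite}, an automorphism $\tau$ over $Z$ maps $y'$ to $y$ and fixes the component of $x$. Then $[xy]=\rho_Y([\tau(x)y])=\rho_Y([xy'])=[xy']$. Since $X$ has finitely many components, one of them contains such a vertex for every $W$. All components are conjugate over $Z$, so each of them does.
\end{proof}

\section{Minimally omitted graphs}\label{sec:omitted}

In this section, we prove Theorem~\ref{theo:a}. We first treat the color $c$ and then deduce the general case.

Two colors $\alpha,\beta$ are \emph{adjacent} if the triangle with colors $\alpha,\beta,c$ is realized. Every color is adjacent to itself. A \emph{cluster} is a set of pairwise adjacent colors. From now on, a \emph{line} on $D$ is a set of rows that is realized by a finite $c$-clique. A set of rows is \emph{admissible} if each of its rows is realized and the values at each vertex form a cluster. Lines are admissible, and we show the converse.

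\begin{theorem}\label{theo:lines}
Every admissible set of rows is a line.
\end{theorem}

We keep the notation of Theorem~\ref{theo:folding}(i). Let $\rho_j\colon C\to C_j$ be the composition of the first $j-1$ replacements $\alpha_i\mapsto\alpha_i'$. Applying $\rho_j$ to all edges at one vertex preserves the age. We prove the following two statements by downward induction on $j$.
\begin{itemize}
\item[$(\mathrm L_j)$] If all edges in $D$ have colors in $C_j$, then every admissible set of $C_j$-valued rows on $D$ is a line.
\item[$(\mathrm K_j)$] If $L$ is a finite $c$-clique, then every sort over $L$ whose colors to $L$ lie in $C_j$ has only one component.
\end{itemize}
Theorem~\ref{theo:lines} is $(\mathrm L_1)$.

\begin{Remark}\label{rem:basic}
The following are immediate from Theorem~\ref{theo:folding}(i). In (ii)--(iv), let $j<k$, let all edges in $D$ have colors in $C_j$, and let $R$ be a $C_j$-valued line on $D$.
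\begin{enumerate}[(i)]
\item The constant row $m$ is realized on every finite set, and hence by arbitrarily large $c$-cliques. So if two vertices are joined to all of a $c$-clique $L$ by $m$, then they are connected by a $c$-path with the same property. This proves $(\mathrm K_k)$. Statement $(\mathrm L_k)$ is trivial.
\item Every color in $C_j$ that is adjacent to $\alpha_j$ is adjacent to $\alpha_j'$. The maps $\rho_i$ preserve adjacency.
\item If $r\in R$ and $r(y)=\alpha_j$, then $R+r[y\to\alpha_j']$ is a line. Indeed, clone a vertex realizing $r$ and fold at $y$.
\item Suppose that the restriction of $R$ to $D_0\subseteq D$ remains a line when a row $r_0$ is added. Then $r_0$ extends to a row $r$ with values in $C_{j+1}$ on $D\setminus D_0$ such that $R+r$ is a line. Indeed, extend the clique by a vertex realizing $r_0$. At each $y\in D\setminus D_0$, apply $\rho_j$ and, if necessary, fold the new edge.
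\end{enumerate}
\end{Remark}

\subsection{Connected sorts and good quadruples}

\begin{lemma}\label{lem:connected}
For $j<k$, statement $(\mathrm L_{j+1})$ implies $(\mathrm K_j)$.
\end{lemma}

\begin{proof}
Suppose that $b,b'$ lie in different components of a sort $P$ over $L$ as in $(\mathrm K_j)$. If $[bb']=\alpha_i$ with $i\leq j$, clone $b'$ by $c$ over $L+b$, fold the new edge at $b$, and replace $b'$ by the clone. Hence we may assume that $[bb']\in C_{j+1}$.

Every vertex of $L$ has a constant row on $\{b,b'\}$. We change $L$ one vertex at a time until all these rows have the value $m$. Let $z$ be a vertex of the current clique with value $\alpha_i$, where $i$ is minimal. There is a vertex $z'$ with constant value $\alpha_i'$ that is joined to the whole current clique by $c$. For $i=j$, this follows from Remark~\ref{rem:basic}(iii), and for $i>j$ from Remark~\ref{rem:basic}(ii) and $(\mathrm L_{j+1})$. We replace $z$ by $z'$. In this way, we obtain cliques $L=L_0,\dots,L_h$, viewed as tuples. Let $P_l$ be the sort over $L_l$ that corresponds to $P$.

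Every component of $P_l$ meets $P_{l+1}$, since $z$ can be cloned over representatives of all components. Moreover, whether two vertices of $P_l$ lie in the same component depends only on the color between them, and not on $l$. So an automorphism over $L_l\cup L_{l+1}$ that fixes all components of $P_{l+1}$ also fixes all components of $P_l$.

By Remark~\ref{rem:basic}(i) and Theorem~\ref{theo:folding}(ii), each component of $P_h$ contains a vertex that sends the same color to $b$ and $b'$. Some automorphism fixes these vertices and all $L_l$ pointwise and exchanges $b$ and $b'$. It fixes all components of $P_h$, and hence all components of $P$. This is a contradiction.
\end{proof}

If the rows of a line are listed in some order, then the \emph{profile} of a vertex $y$ is the list of the distinct values at $y$, in order of first appearance.

\begin{lemma}\label{lem:profiles}
Assume $(\mathrm K_j)$, and consider $C_j$-valued lines with listed rows.
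\begin{enumerate}[(i)]
\item If two lines on $D$ have the same profile at every vertex, then their union is a line.
\item Suppose that a line on $\{x,x'\}$ has the same profile at $x$ and $x'$. If $a,b$ realize rows of this line and $[ab]=c$, then $(a,b,x,x')$ is good.
\end{enumerate}
\end{lemma}

\begin{proof}
By appending repetitions, we may assume that the lists have a common length $n$ and contain every row at least twice. Define the profile of a word over $C_j$ in the same way as above. We use the Graham--Rothschild theorem~\cite{GR71}, applied once for each profile, in the following form. For a given number of labels and large $N$, every labeling of $C_j^N$ admits a surjection $\sigma\colon\{1,\dots,N\}\to\{1,\dots,n\}$ such that the label of $g\circ\sigma$, for $g\in C_j^n$, depends only on the profile of $g$.

Take a $c$-edge with a forcing set $F$ and clone its ends. We obtain a $c$-clique $L=\{a_1,\dots,a_N,b_1,\dots,b_N\}$ such that $F$ is forcing for all edges $a_ib_l$. For each given line and each surjection $\sigma$, choose a copy of its domain on which $a_i$ and $b_i$ realize row number $\sigma(i)$, for all $i$. By $(\mathrm K_j)$, any two of the chosen vertices that are twins over $L$ are connected by a $c$-path in their sort. Let $W$ consist of the chosen vertices and these paths.

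We now choose $F$ anew, with the same type over $L$, by applying Theorem~\ref{theo:folding}(ii) to one vertex after the other. At every stage, each path stays within a single sort over $L$ and the vertices chosen so far. In the end, the colors from a vertex of $W$ to $F$ depend only on its colors to $a_1,\dots,a_N$. This defines a labeling of $C_j^N$, with one extra label for words that do not occur. The number of labels is independent of $N$. Choose $\sigma$ as above and consider the corresponding copies.

In (ii), the copies of $x$ and $x'$ are twins over $F$, and a suitable edge $a_ib_l$ completes the quadruple. In (i), an automorphism over $F$ identifies the two copies of $D$. Then the $a_i$ realize the first line and the images of the $b_l$ realize the second. We may take these two cliques disjoint, and all edges between them can be recolored with~$c$.
\end{proof}

\begin{lemma}\label{lem:cluster}
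Assume $(\mathrm L_j)$ and $(\mathrm K_j)$. Let $[ab]=c$, and let the other five colors of the quadruple $(a,b,x,x')$ lie in $C_j$. If the four colors between $\{a,b\}$ and $\{x,x'\}$ form a cluster, then the quadruple is good.
\end{lemma}

\begin{proof}
Call colors $s,s'$ \emph{partners} if the triangle with colors $s,s',[xx']$ is realized. Let $S\subseteq C_j$ be maximal among the clusters that contain the four colors and in which every element has a partner. By $(\mathrm L_j)$, the ordered pairs of partners in $S$ form a line on $\{x,x'\}$. Let the clique $L$ realize it.

Clone $x'$ by $c$ over $L+x$ and apply $\rho_j$ at the clones. This gives a $\rho_j(c)$-clique $\{x_s'\colon s\in S\}$ of copies of $x'$. By $(\mathrm L_j)$ for a single vertex, some vertex sends all colors of $S$ to a $c$-clique. Applying $\rho_j$ shows that the row $x_s'\mapsto s$ is realized. By $(\mathrm L_j)$ again, it is realized by a vertex $z\neq x$ that is joined to all of $L$ by $c$. The color $[zx]$ is adjacent to, and a partner of, every element of $S$. The same then holds for $u=\rho_j([zx])$, so $u\in S$ by maximality.

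List first the row $(u,u)$, then $(s,u)$ and $(u,s)$ for each $s\in S$ in turn, and then the remaining rows. The two profiles agree, so Lemma~\ref{lem:profiles}(ii) applies.
\end{proof}

\subsection{\texorpdfstring{Proof of Theorem~\ref{theo:lines}}{Proof of Theorem 5.1}}

Throughout this subsection, let $j<k$ and assume $(\mathrm L_{j+1})$ and $(\mathrm K_{j+1})$. Then $(\mathrm K_j)$ holds by Lemma~\ref{lem:connected}, and it remains to prove $(\mathrm L_j)$. Write $\alpha=\alpha_j$ and $\alpha'=\alpha_j'$. All edges in $D$ and all rows have colors in $C_j$. A row is \emph{$\alpha$-free} if its values lie in $C_{j+1}$.

\begin{lemma}\label{lem:exchange}
Let $R$ be a set of rows on $D$, let $p,q\in R$ be distinct, and let $x\in D$. Suppose that $\{p(x),q(x),s,s'\}$ is a cluster in $C_{j+1}$. If $R-p+p[x\to s]$ and $R-q+q[x\to s']$ are lines, then so is $R$.
\end{lemma}

\begin{proof}
Realize the restriction of $R$ to $D-x$ by a $c$-clique $L$ with one vertex for each row of $R$. Let $a$ and $b$ correspond to $p$ and $q$. The graph $D$ and the set $R$ prescribe a row $t$ for $x$ on $(D-x)\cup L$, and we have to show that $t$ is realized. By assumption, $t[a\to s]$ and $t[b\to s']$ are realized, and we may use two distinct vertices. By folding, we move the color between them into $C_{j+1}$. Now apply Lemma~\ref{lem:cluster} for $j+1$ and Lemma~\ref{lem:good}.
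\end{proof}

\begin{Remark}\label{rem:onecolumn}
Suppose that $p,q\in R$ differ only at $x$, where they take adjacent values in $C_{j+1}$. Taking $s=q(x)$ and $s'=p(x)$, we see that $R$ is a line if $R-p$ and $R-q$ are lines. By induction on its size, every cluster in $C_j$ is therefore a line on a single vertex. This is $(\mathrm L_j)$ for $|D|=1$.
\end{Remark}

\begin{lemma}\label{lem:alphafree}
Every admissible set of $\alpha$-free rows on $D$ is a line.
\end{lemma}

\begin{proof}
We use induction on the number of $\alpha$-edges in $D$. If there are none, the claim is $(\mathrm L_{j+1})$. Let $xv$ be an $\alpha$-edge. We first show:
\begin{itemize}
\item[$(*)$] Let $R$ be an admissible set of $\alpha$-free rows and $p\in R$. If $R-p$ is a line, then $R-p+p[x\to s]$ is a line for some $s\in C_{j+1}$ adjacent to $p(x)$.
\end{itemize}
When $xv$ is folded, $R$ remains admissible, and so it becomes a line by induction. Realize it by a clique $L$ with one vertex for each row, where $a$ corresponds to $p$. Write $x'$ for the folded version of $x$, and let $t$ be the row prescribed for $x$ on $B=(D-x)\cup L$. Since $R-p$ is a line, $t$ is realized on $B-a$. Clone a vertex realizing it by $c$, and fold the new edge at $v$. The clone has the row of $x'$ on $B-a$. Hence some vertex $x''\neq a$ with $[x'x'']=c$ realizes $t$ on $B-a$. The color $[x''a]$ is adjacent to $[x'a]=p(x)$, and folding at $x''$ shows that $s=\rho_{j+1}([x''a])$ is as required.
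\medskip

Now let $R$ be a minimal counterexample, and let $p,q\in R$ be distinct. Choose $s$ by $(*)$ and put $p^*=p[x\to s]$. The set $R+p^*$ is admissible. By Remark~\ref{rem:onecolumn}, the set $R-q+p^*$ is a line; in particular, $p^*\neq q$. Applying $(*)$ to $R+p^*$ and $q$, we find $s'\in C_{j+1}$ adjacent to $q(x)$ such that $R-q+p^*+q[x\to s']$ is a line. Then $\{p(x),q(x),s,s'\}$ is a cluster, and $R$ is a line by Lemma~\ref{lem:exchange}.
\end{proof}

\begin{lemma}
Statement $(\mathrm L_j)$ holds.
\end{lemma}

\begin{proof}
Let $R$ be admissible on $D$. We use induction on $|D|$, and then on the total number $h$ of entries $\alpha$ in $R$. By Remark~\ref{rem:onecolumn} and Lemma~\ref{lem:alphafree}, we may assume that $|D|\geq2$ and that $p(v)=\alpha$ for some $p\in R$ and $v\in D$. We first show:
\begin{itemize}
\item[$(**)$] Let $Q$ be a line containing $p$, and let $Q+q$ be admissible with at most $h$ entries $\alpha$. If $q$ agrees with some row of $Q$ at some vertex $y$, then $Q+q$ is a line.
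\end{itemize}
We may assume $q\notin Q$. By induction on $|D|$ and Remark~\ref{rem:basic}(iv), there is a line $Q+q^*$ such that $q^*$ agrees with $q$ on $D-y$ and $q^*(y)\neq\alpha$. Add $\alpha$-free rows for as long as the result is a line. Call the outcome $Q_1$, let $Q_0$ be the set of its $\alpha$-free rows, and let $S_x$ be its set of values at $x\in D$. Then $q(x)\in S_x$ for all $x$. By Remark~\ref{rem:basic}(iii), the rows of $Q_0$ take all values in $S_x-\alpha$ at $x$, and $\alpha'\in S_v$. By Remarks~\ref{rem:onecolumn} and~\ref{rem:basic}(iv), the set $S_x$ contains every color of $C_{j+1}$ that is adjacent to all of $S_x$.

The set $Q_2=(Q-p+p[v\to\alpha']+q)\cup Q_0$ is admissible and has fewer than $h$ entries $\alpha$. So it is a line. Its value sets are the $S_x$, except that $\alpha$ may be missing at $v$. By Remarks~\ref{rem:onecolumn} and~\ref{rem:basic}(iv), we can add to this line a row with value $\alpha$ at $v$ and values in $C_{j+1}$ elsewhere. Its value at $x\neq v$ is adjacent to all of $S_x$ and hence lies in $S_x$. List both $Q_1$ and the enlarged line $Q_2$ starting with $Q_0$. Their profiles agree, so their union is a line by Lemma~\ref{lem:profiles}(i). This proves $(**)$.
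\medskip

Next we enlarge $R$ by $\alpha$-free rows, keeping it admissible. First add the row $p_0$ obtained from $p$ by folding all entries $\alpha$. Then, for each value $\beta\neq\alpha$ of $R$ at $v$, add two rows that agree outside $v$ and take the values $\alpha'$ and $\beta$ at $v$. They are found as follows. Folding the entries $\alpha$ at $v$ turns the current set $R$ into an admissible set with fewer than $h$ entries $\alpha$, and hence into a line. Clone $v$ by $c$ over the rest of $D$ and a clique realizing this line, and apply $\rho_j$ at the clone $v'$. On $\{v,v'\}$, the clique has constant $\alpha$-free rows. The row $(\alpha',\beta)$ is realized there, since $\alpha'$ and $\beta$ are adjacent. By Lemma~\ref{lem:alphafree} and Remark~\ref{rem:basic}(iv), it extends to an $\alpha$-free row on $D+v'$ that can be added to the line. Its restrictions to $D$ and to the copy $D-v+v'$ of $D$ are the required rows.

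By Remark~\ref{rem:basic}(iii), the set $\{p,p_0\}$ is a line. Using $(**)$, we add to it first the new rows with value $\alpha'$ at $v$, and then the other new rows, which agree with the former outside $v$. Now every value of $R$ at $v$ occurs in the line, so $(**)$ allows us to add all remaining rows.
\end{proof}

This completes the induction and the proof of Theorem~\ref{theo:lines}.

\subsection{\texorpdfstring{Proof of Theorem~\ref{theo:a}}{Proof of Theorem A}}

We only need Theorem~\ref{theo:lines} for two rows. It says that realized rows whose values are adjacent at every vertex are realized by the ends of a $c$-edge. It has the following consequence.

\begin{Remark}\label{rem:adjust}
Let $r$ be a row on $D$ that is realized on $D-y$. Suppose that some realized row on $D$ is adjacent to $r$ at every vertex and equal to $r$ at $y$. Then $r[y\to s]$ is realized for some color $s$ adjacent to $r(y)$. Indeed, a vertex realizing the second row has a $c$-neighbor outside $D$ that realizes $r$ on $D-y$.
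\end{Remark}

\begin{proof}[Proof of Theorem~\ref{theo:a}]
Suppose that a minimally omitted graph on at least four vertices has an edge $ab$ of minimal color $\gamma$. Removing a third vertex leaves a set $D\subseteq G$ with $|D|\geq3$ and a row $t$ on $D$ that is not realized, although all its proper restrictions are. Fold the entries of $t$ one at a time. The proper restrictions stay realized, and we end with the constant row $m$, which is realized. Replacing $t$ by the last row that is not realized, we may assume that $t$ differs from a realized row in a single entry, by adjacent colors. Directly or by Remark~\ref{rem:adjust}, we find a color $s$ adjacent to $t(a)$ such that $t[a\to s]$ is realized.

Clone $a$ by $c$ to a vertex $a'$, and extend $t$ to a row $r$ with $r(a')=s$. This row is realized on $D+a'-b$. To see this, take a vertex $z$ realizing $t$ on $D-a-b$, and apply Theorem~\ref{theo:lines} to the two rows prescribed for $a$ and $a'$ on $D-a-b+z$. The row $r[a\to s]$ is realized by cloning. By Remark~\ref{rem:adjust}, the row $r[b\to s']$ is realized for some $s'$ adjacent to $t(b)$. In particular, $t[b\to s']$ is realized, and so are all four triangles with one side $\gamma$, one side in $\{t(a),s\}$ and one side in $\{t(b),s'\}$. For the triangle with sides $\gamma,t(a),t(b)$, we use $|D|\geq3$.

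Take a forcing set $F$ for $ab$, and now let $a',b'$ arise from cloning $a$ and $b$ by $c$ in the graph on $F+a+b$. Applying Theorem~\ref{theo:lines} to the four triangles, first for the pair $a,a'$ and then for the pair $b,b'$, we find a vertex with colors $(t(a),s,t(b),s')$ to $(a,a',b,b')$. Let $f$ be its row on $F$. Then the extensions of $f$ by $(s,t(b))$ and by $(t(a),s')$ are both realized on $F+a+b$. By Theorem~\ref{theo:lines}, they are realized by a $c$-edge, which forms a good quadruple with $a$ and $b$.

By Theorem~\ref{theo:lines} again, $t[a\to s]$ and $t[b\to s']$ are realized by a $c$-edge $xx'$. The quadruple $(a,b,x,x')$ has the same colors as the previous one, so it is good. By Lemma~\ref{lem:good}, the row $t$ is realized, a contradiction.
\end{proof}

\section{Classification}\label{sec:classification}

\subsection{Helly systems}

Let $T$ be a set of triangles, written as unordered triples of colors. Add a symbol $0$ for equality. For $\alpha,\beta\in C$, let $\alpha\circ\beta$ consist of all $\gamma$ with $\alpha\beta\gamma\in T$, together with $0$ if $\alpha=\beta$. Let $0$ be neutral, and extend $\circ$ to sets by taking unions. This product is commutative. If it is associative, then every nonempty word $w$ over $C$ has a product $\pr{w}\subseteq C+0$, which does not depend on the order of the letters. We call $w$ \emph{consistent} if $0\in\pr{w}$. Thus $\pr{v}$ meets $\pr{w}$ if and only if $vw$ is consistent.

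\begin{definition}\label{def:helly}
Put $\ell=2|C|^2$. The set $T$ is a \emph{Helly system} if $\circ$ is associative, every word of length at least $\ell$ has product $C+0$, and every family of pairwise intersecting products has a common element in $C$.
\end{definition}

These conditions can be checked in finite time. Let $\mA_T$ be the class of finite graphs all of whose triangles lie in $T$. A \emph{partial graph} is a finite edge-colored graph that need not be complete. A \emph{completion} assigns colors to the missing edges.

\begin{lemma}\label{lem:helly}
The set $T$ of triangles realized in $G$ is a Helly system.
\end{lemma}

\begin{proof}
The product describes the composition of the color relations in $G$, so it is associative. As in Lemma~\ref{lem:mixing}, the relation $\mu^{2|C|}$ is an equivalence relation containing $c$, for every color $\mu$. It is total by primitivity. So words of length at least $\ell$ have full product.

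The class $\mA_T$ has strong amalgamation. It suffices to consider two one-point extensions of a graph $A$. Replace the colors inside $A$ by minimal weakenings. Both extensions stay in $\mA_T$, and they are now realized by Theorem~\ref{theo:a}. An amalgam in $G$ provides a color that also solves the original problem.
\medskip

Next, let $P$ be a partial graph with a completion in $\mA_T$. Add a vertex $z$ joined to all vertices of $P$, such that all triangles through $z$ lie in $T$. We claim that $P+z$ has a completion in $\mA_T$. Folding the edges at $z$ one at a time keeps the triangles in $T$. It ends with the constant color $m$, for which the claim is clear. So it suffices to undo a single fold, at an edge $zv$, in a given completion. Let $U$ be the set of neighbors of $v$ in $P$. The graph on $U+v+z$ stays in $\mA_T$ when the fold is undone. Amalgamating it over $U+z$ with the completion minus $v$ proves the claim.
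\medskip

Now let $\pr{w_1},\dots,\pr{w_r}$ intersect pairwise. We use induction on $r$ and then on the length of $w_r$. The cases in which $r=1$ or some word is a single letter are clear. Write $w_r=\alpha w'$. Let $P$ consist of internally disjoint paths from $x$ to $y$ with words $w_1,\dots,w_{r-1}$. By induction on $r$, it has a completion in $\mA_T$; here repeated vertices of a walk in $G$ are separated by cloning. The products of $\alpha w_1,\dots,\alpha w_{r-1},w'$ intersect pairwise, so they have a common element $\beta\in C$. Hence we can join a new vertex $z$ to all of $P$ such that $[zx]=\alpha$, $[zy]=\beta$, and all triangles through $z$ lie in $T$. In a completion of $P+z$, the color $[xy]$ lies in $\pr{w_1},\dots,\pr{w_{r-1}}$ and in $\alpha\circ\beta\subseteq\pr{w_r}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:b}]
Given $G$, let $T$ be its set of triangles and $\mH$ its set of minimally omitted graphs on at least four vertices. By Lemma~\ref{lem:helly}, the set $T$ is a Helly system. Every color is dominated by a minimal weakening, and by Theorem~\ref{theo:a}, minimal colors do not occur in $\mH$.

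Conversely, let $T$ and $\mH$ be as in the statement, and let $A+a$ and $A+b$ belong to the class. For distinct $x,y\in A$, the color $[xy]$ lies in both $[ax]\circ[ay]$ and $[bx]\circ[by]$. Hence the products $[ax]\circ[bx]$, for $x\in A$, intersect pairwise. They have a common color, and by domination we can choose it not to occur in $\mH$. Giving this color to $ab$ yields an amalgam in the class. So the class has strong amalgamation, and its Fra\"iss\'e limit is infinite. The limit realizes all triangles in $T$. As long words have full product, every color forms a connected graph, so the limit is primitive.
\end{proof}

\subsection{Three colors}

\begin{proof}[Proof of Theorem~\ref{theo:c}]
Let $T$ be the set of triangles of $G$. Suppose that some color lies in all products $\alpha\circ\beta$. Then so does a minimal weakening of it. By Theorem~\ref{theo:a}, this color occurs in no minimally omitted graph, and we are in case (i). Otherwise, Lemma~\ref{lem:helly} yields an inconsistent word of length four.

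Name the colors so that $m=3$. Then $3\in\gamma\circ3$ for all $\gamma$. We claim that $3\in\pr{w}$ for every word $w$ of length three. This is clear if $w$ contains $3$, so by symmetry let $w$ be $111$ or $112$. If $3\in1\circ1$, we are done. Otherwise, the connectivity of color $1$ forces $2\in1\circ1$ and $3\in1\circ2$, and the claim follows again. So the inconsistent word does not contain $3$. Its letters do not all have even multiplicity, and we may assume that it is $1112$. That is, $1\circ1$ and $1\circ2$ are disjoint.

Join colors $\alpha,\beta$ if $1\alpha\beta\in T$, allowing loops. This auxiliary graph is connected by primitivity, and the colors $1$ and $2$ have no common neighbor in it. Hence $112\in T$, the triangles $111$ and $122$ are omitted, and exactly one of $113$ and $123$ lies in $T$. If $123\notin T$, then $1\circ2=\{1\}$, so no edge of color $2$ leaves the $1$-neighborhood of a vertex. This contradicts primitivity. So $123\in T$ and $113\notin T$. Now $c\in1\circ1=\{0,2\}$ gives $c=2$, and thus $222\in T$. Moreover, $3\in1\circ(1\circ2)=\{2\}\cup(2\circ2)$ gives $223\in T$. So the omitted triangles are precisely $111$, $113$ and $122$. The triangles $112$, $123$ and $133$ show that the colors $2$ and $3$ have no proper weakenings. By Theorem~\ref{theo:a}, a larger minimally omitted graph would be a clique of color $1$, which is impossible. We are in case (ii).
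\medskip

Conversely, the classes in (i) admit amalgamation with the color $3$. In (ii), all products $\alpha\circ\beta$ contain both $2$ and $3$, apart from $1\circ1=\{0,2\}$ and $1\circ2=\{1,3\}$. These two cannot both occur as $[ax]\circ[bx]$ and $[ay]\circ[by]$ in an amalgamation problem, since $[xy]$ would lie in both. So the class has strong amalgamation. In both cases, the triangles show that every color forms a connected graph in the limit.
\end{proof}

\subsection{Completions}

We finally derive the consequences mentioned in the introduction. Let $T$ be the Helly system of $G$. List the words of length less than $\ell$ as $w_1,w_2,\dots$ by decreasing length; among the single letters, put the minimal colors first. Given a nonempty set $S\subseteq C$, run through this list. If $\pr{w_i}$ meets the current set, \emph{accept} $w_i$ and pass to the intersection. Exactly one color survives. It is the least element of $S$ in a fixed linear order on $C$, namely the lexicographic order given by membership in the sets $\pr{w_i}$.

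\begin{theorem}\label{theo:completion}
A partial graph $P$ has a realized completion if and only if its complete subgraphs are realized and its closed walks of length less than $\ell$ are consistent. In this case, a realized completion is obtained by giving each missing edge $xy$ the least color that lies in the products of all walks from $x$ to $y$.
\end{theorem}

\begin{proof}
The conditions are clearly necessary. If they hold, then all closed walks are consistent. By Lemma~\ref{lem:helly}, the set $S(x,y)$ of colors lying in the products of all walks between distinct vertices $x,y$ is nonempty. Run the above procedure on each of these sets. Let $P_i$ arise from $P$ by adding an auxiliary edge $xy$ labeled with the word $w_h$ whenever $h\leq i$ and $w_h$ is accepted for $S(x,y)$.

We claim that all closed walks in $P_i$ are consistent. Otherwise, take $i$ minimal and an inconsistent closed walk with the fewest auxiliary edges labeled $w_i$. Let $xy$ be one of them, and let $v$ be the word of the rest of the walk. Then $\pr{v}$ misses $\pr{w_i}$, so it misses the surviving color of $S(x,y)$. Hence the rest is neither a walk in $P$ nor a single auxiliary edge. It follows that $v$ is longer than $w_i$. As its product is not full, $v$ was considered earlier and rejected for $S(x,y)$. By the Helly property, $\pr{v}$ misses the product of some walk from $x$ to $y$ in $P_{i-1}$. Replacing the edge $xy$ by this walk gives a smaller counterexample. This proves the claim.

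The surviving colors are accepted single letters, so they form a completion in $\mA_T$. Products of words of length at least two are closed under weakening. Hence the color given to a missing edge is minimal. By Theorem~\ref{theo:a}, a minimally omitted subgraph of the completion would be a complete subgraph of $P$. So the completion is realized.
\end{proof}

\begin{corollary}\label{cor:ramsey}
Every PUH graph has a stationary independence relation in the sense of~\cite{TZ13}. Its age has the extension property for partial automorphisms, and the class of all linearly ordered members of its age is a Ramsey class.
\end{corollary}

\begin{proof}
Call $A$ and $A'$ independent over $B$ if $A\cap A'\subseteq B$ and, for all $a\in A\setminus B$ and $a'\in A'\setminus B$, the color $[aa']$ is the least color lying in $[ab]\circ[ba']$ for all $b\in B$. Invariance, symmetry and stationarity are clear. Existence follows from Theorem~\ref{theo:completion}, since a walk from $a$ to $a'$ in a free amalgam can be shortened to length two without enlarging its product. Enlarging $B$ shrinks the set of available colors but keeps $[aa']$ in it, which gives monotonicity. Transitivity follows from existence, monotonicity and stationarity.

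For the other claims, we use the following results on a strong amalgamation class of graphs. Suppose that for some $\ell$, a partial graph has a completion in the class whenever its complete subgraphs belong to the class and its subgraphs on at most $\ell$ vertices map homomorphically into members of the class. Then the ordered class is a Ramsey class~\cite{HN19}. If the completion can always be chosen to retain all automorphisms, then the class has the extension property for partial automorphisms~\cite{HKN22}. Both hypotheses hold by Theorem~\ref{theo:completion}.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

We showed that an infinite primitive ultrahomogeneous graph with finitely many edge colors is given by a Helly system of triangles and a set of Henson constraints, and we listed these graphs for three colors. The decisive step was Theorem~\ref{theo:folding}, which replaces the case analysis of small amalgamation problems by one argument for all sets of colors. For two colors, it already says that one color is a weakening of the other, which is the primitive case of~\cite{LW80}.
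\medskip

Theorem~\ref{theo:a} does not extend verbatim to neighboring settings. It fails for the finite rook's graph on nine vertices, and for the dense local order among tournaments. In the presence of imprimitive vertex color classes, it fails for the graph $F_{\aleph_0,\aleph_0}$ of~\cite{BH23}, which obeys a parity condition on four vertices. It would be interesting to know whether, in the imprimitive symmetric case, the minimally omitted graphs other than Henson constraints still have bounded size. For asymmetric colors, one may ask whether circular orders are the only obstruction to folding.

\end{document}
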